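\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The marked length spectrum conjecture for $1/9$-pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, two manifolds with sectional curvature between $-9$ and $-1$ and the same marked length spectrum are isometric. So are any two quarter-pinched manifolds with the same marked length spectrum. The manifolds may be closed, or complete of finite volume. Neither is assumed to be locally symmetric, and the metrics need not be close.
\end{abstract}

\maketitle

\section{Introduction}

For $\gamma\in\pi_1(M)$, let $\ell_M(\gamma)$ be the infimum of the lengths of the loops freely homotopic to $\gamma$. Burns and Katok \cite{BK} conjectured that this \emph{marked length spectrum} determines a closed negatively curved manifold up to isometry. We prove their conjecture, and its finite volume analogue, under a pinching condition independent of the dimension.

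\begin{thm}\label{main}
Let $M$ and $N$ be connected complete Riemannian manifolds of finite volume and dimension at least $2$. Assume either that
\begin{itemize}
\item[(a)] the sectional curvatures of both lie in $[-9,-1]$, or that
\item[(b)] each is quarter-pinched, that is, has sectional curvatures in $[-4s^2,-s^2]$ for its own $s>0$.
\end{itemize}
Then every isomorphism $\Phi:\pi_1(M)\to\pi_1(N)$ with $\ell_N\circ\Phi=\ell_M$ is induced by an isometry.
\end{thm}

\noindent(This is deduced from Theorem \ref{moebius thm}.) The theorem covers manifolds with no locally symmetric metric, such as the almost hyperbolic examples of \cite{GT,FJ,On}.

The conjecture was proved for surfaces by Otal \cite{Ot1} and Croke \cite{Cr}, and within a conformal class by Katok \cite{Ka}. Hamenst\"adt \cite{Ha} proved it when one manifold is locally symmetric, by showing that the volumes agree and applying the minimal entropy theorem of Besson--Courtois--Gallot \cite{BCG}. Storm \cite{St} extended the entropy theorem to finite volume, and Peign\'e--Sambusetti \cite{PS} proved length rigidity for cusped hyperbolic manifolds.

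Away from symmetric metrics, Guillarmou--Lefeuvre \cite{GL} proved rigidity for two metrics that are close in a $C^k$ topology with $k$ large. See \cite{GBL} for hyperbolic cusps. For metrics that are far apart, it was known that the manifolds are bi-Lipschitz homeomorphic \cite{Bi2}, and that closed strictly quarter-pinched ones have equal volume \cite{Ha}. The conjecture is listed as open in higher dimensions in \cite{Hu}. We do not settle it without pinching, and our proof needs the pinching on both manifolds.

\begin{cor}\label{cor}
(1) Let $M,N$ be as in Theorem \ref{main}, of dimension at least $3$. If a homeomorphism conjugates their geodesic flows, preserving time, then they are isometric.

(2) Let $g_0,g$ be quarter-pinched negatively curved metrics on a closed manifold. Let $h$ denote volume entropy, and let $I(g_0,g)$ be the geodesic stretch of $g$ for the measure of maximal entropy of $g_0$. Equality holds in Knieper's inequality $h(g)\,I(g_0,g)\ge h(g_0)$ if and only if $g_0$ and $g$ differ by a homothety homotopic to the identity.
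\end{cor}

\section{Sketch of the proof}

Let $X,Y$ be the universal covers, $n$ their dimension, and $\Gamma$ the fundamental group. The argument of \cite{BCG,St} starts from a known minimal cycle, which is supplied by the symmetric space. Here we find a minimal $n$-cycle in $(X\times Y)/\Gamma$ by the direct method, and show that it is the graph of an isometry.

Equality of length spectra matches the Busemann functions of $X$ with those of $Y$. This gives a $\Gamma$-invariant ``distance'' $\rho(x,y)$ between a point of $X$ and a point of $Y$. It suffices to find, for each $x$, a point $y$ with $\rho(x,y)=0$. Put $\Omega=\{\rho\le 5/4\}$.

\medskip
\noindent\textbf{Part 1} (Sections \ref{field}--\ref{divergence})\textbf{:} \emph{Construct an invariant vector field $V$ on $X\times Y$ whose divergence along $n$-dimensional submanifolds of $\Omega$ is positive wherever $\rho>0$.}

The difference of matched Busemann functions is a function on the unit sphere at $x$. We regularize it by a sup-convolution and take its first moment. This is the $X$ component of $V$, and the $Y$ component is defined symmetrically. The divergence is then an integral over one unit sphere. Neither component alone has a sign, but the sum of the two integrands is nonnegative at each unit vector. Because the estimate is pointwise, the pinching does not depend on $n$.

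\medskip
\noindent\textbf{Part 2} (Sections \ref{confinement}--\ref{minimal})\textbf{:} \emph{Find a cycle of degree one over $M$ that is supported in $\{\rho=0\}$.}

We minimize mass among cycles in $\Omega/\Gamma$. The minimizer might touch the boundary, but a reflection argument shows that $-V$ points inward there. So $-V$ is an allowed variation, and by Part 1 it decreases mass unless $\rho=0$ on the cycle. No regularity theory is needed. Cusps produce no error terms, since the cycle has finite mass and $V$ has bounded size and derivative on $\Omega$.

\medskip
Several ingredients come from earlier work. The function $\rho$ is due to Biswas \cite{Bi1}, building on Bourdon \cite{Bou}. Minimal graphs in a product of hyperbolic surfaces were studied by Schoen \cite{Sc}. Variations of currents are summed over a family of directions in Lawson--Simons \cite{LS}. The first moment defining $V$ is modeled on the Steiner point of a convex body and on the projections of Burago--Ivanov \cite{BI}.

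\section{Preliminaries}

\subsection{Busemann functions}
Let $X$ be a complete simply connected manifold with $-b^2\le K\le -a^2<0$. For $\theta\in\partial X$, let $B_\theta$ be its Busemann function, normalized at a basepoint, and put $\nu_\theta=\nabla B_\theta$. The map $\theta\mapsto\nu_\theta(x)$ is a homeomorphism onto the unit sphere $S_xX$. By \cite{HI}, $B_\theta$ is $C^2$ and its Hessian $U_\theta$ satisfies
\begin{equation}\label{hess}
U_\theta\nu_\theta=0,\qquad a\le U_\theta\le b\ \text{ on }\nu_\theta^\perp .
\end{equation}
The Gromov product $(\theta|\eta)_x$ of distinct boundary points is continuous and nonnegative, and it vanishes when $\nu_\eta(x)=-\nu_\theta(x)$. The quantity $2(\theta|\eta)_x-B_\theta(x)-B_\eta(x)$ does not depend on $x$. Triangle comparison gives
\begin{equation}\label{angle}
e^{-b(\theta|\eta)_x}\le \sin\tfrac12\angle_x(\theta,\eta)\le e^{-a(\theta|\eta)_x}.
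\end{equation}
The corresponding objects on a second such manifold $Y$ carry a prime.

\subsection{M\"obius maps}
The cross-ratio of four distinct boundary points is
\[
[\theta_1,\theta_2,\theta_3,\theta_4]=(\theta_1|\theta_2)_x+(\theta_3|\theta_4)_x-(\theta_1|\theta_3)_x-(\theta_2|\theta_4)_x .
\]
It is independent of $x$. A homeomorphism $\partial X\to\partial Y$ is \emph{M\"obius} if it preserves cross-ratios. The next lemma is known; see \cite{Ot2,Bi1,PS}.

\begin{lem}\label{boundary}
Let $X/\Gamma$ and $Y/\Gamma$ be complete finite volume manifolds of dimension at least $2$, with curvature between two negative constants. If every $\gamma\in\Gamma$ has the same translation length $\ell(\gamma)$ on $X$ and on $Y$, then there is an equivariant M\"obius homeomorphism $\partial X\to\partial Y$. In particular $\dim X=\dim Y$.
\end{lem}

\begin{proof}
Both actions are geometrically finite with full limit set \cite{Bow1}. They have the same maximal parabolic subgroups, namely the maximal nontrivial subgroups on which $\ell=0$. The boundary of a relatively hyperbolic group is determined by the group and its peripheral subgroups \cite[Thm.~9.4]{Bow2}. So there is an equivariant homeomorphism $\partial X\to\partial Y$. It matches the attracting and repelling points $\gamma^\pm$ of each loxodromic element.

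For loxodromic $\gamma,\delta$ with distinct fixed points, Otal's formula \cite{Ot2} reads
\[
\lim_{j\to\infty}\big(\ell(\gamma^j\delta^j)-\ell(\gamma^j)-\ell(\delta^j)\big)=2\,[\gamma^-,\gamma^+,\delta^+,\delta^-].
\]
It involves only the two isometries and requires no cocompactness. The pairs $(\gamma^-,\gamma^+)$ are dense in $\partial X\times\partial X$, so all cross-ratios agree by continuity.
\end{proof}

\subsection{The distance from $X$ to $Y$}
Let a group $\Gamma$ act isometrically on $X$ and $Y$. Suppose that an equivariant M\"obius map is given, and use it to identify the two boundaries with one space $\partial$. We recall a construction from \cite{Bi1}.

\begin{lem}\label{rho}
For each $z=(x,y)\in X\times Y$ there is a unique continuous function $\varphi_z$ on $\partial$ such that
\begin{equation}\label{mvt}
\varphi_z(\theta)+\varphi_z(\eta)=2(\theta|\eta)_x-2(\theta|\eta)_y\qquad(\theta\ne\eta).
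\end{equation}
It has the following properties.
\begin{enumerate}
\item $\varphi_z(\theta)-B_\theta(x)+B'_\theta(y)$ is independent of $z$, and $\varphi_{\gamma z}(\gamma\theta)=\varphi_z(\theta)$.
\item $\max\varphi_z=\max(-\varphi_z)$. We denote this number by $\rho(z)$.
\item $\rho$ is convex and $1$-Lipschitz in each variable separately, and
\begin{equation}\label{qi}
|d(x,x_1)-d(y,y_1)|\le\rho(x,y)+\rho(x_1,y_1).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Call the right side of \eqref{mvt} $w(\theta,\eta)$. Then \eqref{mvt} forces
\[
2\varphi_z(\theta)=w(\theta,\alpha)+w(\theta,\beta)-w(\alpha,\beta)
\]
for distinct $\theta,\alpha,\beta$. Since the cross-ratios agree, this expression is independent of $\alpha,\beta$. It defines a continuous solution of \eqref{mvt}. Uniqueness gives property (1).

If $\theta$ maximizes $\varphi_z$ and $\eta$ is opposite to $\theta$ at $x$, then $\varphi_z(\theta)+\varphi_z(\eta)\le0$. If $\theta$ minimizes $\varphi_z$ and $\eta$ is opposite to $\theta$ at $y$, this sum is nonnegative. These two facts prove (2).

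By (1) and (2), $\rho$ is a maximum of Busemann functions in each variable. Finally, \eqref{qi} follows from (1) and the formula $d(x,x_1)=\max_\theta(B_\theta(x)-B_\theta(x_1))$, together with its analogue in $Y$.
\end{proof}

Exchanging $X$ and $Y$ replaces $\varphi$ by $-\varphi$ and leaves $\rho$ unchanged. The next lemma is a weak form of the main result of \cite{Bi2}.

\begin{lem}\label{initial}
If $K_Y\le-1$, there is an equivariant Lipschitz map $\psi:X\to Y$ with $\rho(x,\psi(x))\le1$ for all $x$.
\end{lem}

\begin{proof}
The function $\rho(x,\cdot)$ is proper by \eqref{qi}, and its exponential is strictly convex by \eqref{hess}. So it has a unique minimum point $m(x)$, and $m$ is continuous and equivariant.

Put $z=(x,m(x))$ and let $\theta$ maximize $-\varphi_z$. Some other maximizer $\eta$ makes an angle at least $\pi/2$ with $\theta$ at $m(x)$, since otherwise moving along $-\nu'_\theta$ would decrease $\rho$. Now \eqref{mvt} and \eqref{angle} give $2\rho(z)\le\log2<1$. Hence $d(m(x),m(x_1))\le d(x,x_1)+1$.

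Let $\mu_x$ be the probability measure on $X$ with density proportional to $(\frac12-d(x,\cdot))_+$. Define $\psi(x)$ as the center of mass of $m_*\mu_x$. This measure is supported in the closed convex set $\{\rho(x,\cdot)\le1\}$, which therefore contains $\psi(x)$.

By volume comparison, the total variation of $\mu_x-\mu_{x_1}$ is at most $C\,d(x,x_1)$ with $C$ uniform. When $d(x,x_1)\le1$, both image measures lie in one set of diameter at most $3$. The center of mass in $Y$ is $1$-Lipschitz for the $1$-Wasserstein distance \cite{Stu}, so $\psi$ is Lipschitz.
\end{proof}

\subsection{Currents}\label{currents}
By a \emph{cycle} in a Riemannian manifold we mean a locally rectifiable $n$-current $\Sigma$ with integer multiplicity, zero boundary and finite mass $\mathbf M(\Sigma)$. Its support need not be compact. Its mass measure is $\|\Sigma\|$. We use the following facts \cite{Fe,Si}.
\begin{itemize}
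\item Up to a null set, $\Sigma$ is carried by countably many $C^1$ submanifolds of dimension $n$.
\item A sequence of cycles with bounded masses has a subsequence converging weakly to a cycle, and mass is lower semicontinuous.
\item Let $\Psi$ be locally Lipschitz and proper on the support of $\Sigma$. The mass of $\Psi_\#\Sigma$ is at most $\int J_\Sigma\Psi\,d\|\Sigma\|$, where $J_\Sigma\Psi$ is the tangential Jacobian. If this is finite, $\Psi_\#\Sigma$ is a cycle.
\item If the target has dimension $n$, then $\Psi_\#\Sigma$ is unchanged under a locally Lipschitz homotopy that is proper on the support of $\Sigma$.
\end{itemize}

\section{The vector field}\label{field}

In Sections \ref{field}--\ref{confinement}, $X$ and $Y$ have dimension $n\ge2$, their boundaries are identified as above, and
\begin{equation}\label{pinch}
-9a^2\le K_X\le-a^2,\qquad -9a'^2\le K_Y\le-a'^2,\qquad a,a'\in[1,\tfrac43].
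\end{equation}
Case (a) of Theorem \ref{main} needs only $a=a'=1$. Set
\[
R=\tfrac54,\qquad\Omega=\{z\in X\times Y:\rho(z)\le R\}.
\]

Choose a continuous function $\kappa:[-1,1]\to[\frac12,5]$ such that
\begin{equation}\label{kappa}
\begin{aligned}
&\kappa(c)=1/c&&\text{on }[\tfrac12,1],\\
&2\le\kappa(c)\le\min(5,1/c)&&\text{on }(0,\tfrac12],\\
&\kappa(c)=5&&\text{on }[-\tfrac1{10},0],\\
&\kappa(c)=1/(2|c|)&&\text{on }[-1,-\tfrac1{10}],
\end{aligned}
\end{equation}
and $\int_0^1\kappa=2aR-\frac34$. This is possible: the integrals over $[0,1]$ of functions satisfying \eqref{kappa} fill the interval $(1+\log2,\,1+\log5]$, which contains $[\frac74,\frac{31}{12}]$.

Put $k(c)=-\int_c^1\kappa$. Then $k$ is increasing and $k(1)=0$. Since $\int_{-1/6}^0\kappa=\frac12+\frac12\log\frac53>\frac34$, we have
\begin{equation}\label{k values}
k(0)=\tfrac34-2aR,\qquad k(-\tfrac16)<-2aR.
\end{equation}
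Define $\kappa'$ and $k'$ in the same way from $a'$. (Primes never denote derivatives.)

For $z=(x,y)$, $v\in S_xX$ and $w\in S_yY$, set
\begin{align*}
u(z,v)&=\max_{\theta\in\partial}\Big(\varphi_z(\theta)+\tfrac1a\,k\big(\ip{v}{\nu_\theta(x)}\big)\Big),\\
u'(z,w)&=\max_{\theta\in\partial}\Big(-\varphi_z(\theta)+\tfrac1{a'}\,k'\big(\ip{w}{\nu'_\theta(y)}\big)\Big).
\end{align*}
A point $\theta$ attaining the maximum is called a \emph{contact point}. Define $V=(V_X,V_Y)$ by
\[
V_X(z)=\int_{S_xX}u(z,v)\,v\,dv,\qquad V_Y(z)=\int_{S_yY}u'(z,w)\,w\,dw,
\]
where $dv$ and $dw$ are the round probability measures. The functions being maximized are $C^1$, with derivatives bounded independently of $\theta$. Hence $u$, $u'$ and $V$ are locally Lipschitz. They are also $\Gamma$-invariant. Every statement below about $u$ and $V_X$ holds for $u'$ and $V_Y$ by symmetry.

\begin{lem}\label{contact}
If $z\in\Omega$, then $|V_X(z)|\le R$, and every contact point $\theta$ for $u(z,v)$ satisfies $\ip{v}{\nu_\theta(x)}>-\frac16$.
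\end{lem}

\begin{proof}
We have $u\le R$ because $k\le0$. Testing the boundary point $\eta$ with $\nu_\eta(x)=v$ gives $u\ge-R$. This bounds $V_X$. It also shows that $k(\ip{v}{\nu_\theta})\ge-2aR$ at a contact point. Now apply \eqref{k values}.
\end{proof}

For $\zeta=(\zeta_X,\zeta_Y)\in T_z(X\times Y)$, let $D_\zeta u(v)$ denote the derivative of $u$ as $z$ moves with velocity $\zeta$ and $v$ moves by parallel transport.

\begin{lem}\label{derivative}
Let $L\subset X\times Y$ be a $C^1$ submanifold. At almost every $z\in L$, the restriction $V_X|_L$ is differentiable and
\[
\nabla_\zeta V_X=\int_{S_xX}D_\zeta u(v)\,v\,dv\qquad(\zeta\in T_zL).
\]
Moreover, for almost every $v$ and every contact point $\theta$ for $u(z,v)$,
\begin{equation}\label{du}
D_\zeta u(v)=\ip{p}{\zeta_X}-\ip{\nu'_\theta}{\zeta_Y},
\qquad\text{where }\ p=\nu_\theta+\tfrac1a\,\kappa\big(\ip{v}{\nu_\theta}\big)\,U_\theta v .
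\end{equation}
In particular $|\nabla_\zeta V_X|\le17|\zeta|$.
\end{lem}

\begin{proof}
Restrict $u$ to the sphere bundle over $L$. By the theorems of Rademacher and Fubini, for almost every $z$ this restriction is differentiable at $(z,v)$ for almost every $v$. Use an orthonormal frame of $TX$ whose covariant derivative vanishes at $x$. In this frame $V_X$ is an integral over a fixed sphere, and dominated convergence gives the first assertion.

Let $\theta$ be a contact point at a point of differentiability. The $C^1$ function $\varphi_z(\theta)+\frac1ak(\ip{v}{\nu_\theta})$ of $(z,v)$ touches $u$ from below there, so the two functions have the same differential. Together with Lemma \ref{rho}(1), this gives \eqref{du}. Finally, $|p|\le16$ by \eqref{hess}.
\end{proof}

\section{Two estimates in Euclidean space}\label{estimates}

Let $v$ be a unit vector in $\mathbb R^n$. Write a vector $p$ as $p=Av+p^\perp$ with $p^\perp\perp v$. Call $p$ \emph{admissible for $v$} if
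\[
A\ge1\qquad\text{and}\qquad|p^\perp|^2\le4A\,\frac{A-1}{A+1}.
\]
Call it \emph{strictly admissible} if the second inequality is strict. The first estimate is where the pinching constant enters.

\begin{lem}\label{admissible}
Let $v,\nu$ be unit vectors with $c=\ip{v}{\nu}\ge-\frac16$. Let $U$ be symmetric, with $U\nu=0$ and $1\le U\le3$ on $\nu^\perp$. Then $p=\nu+\kappa(c)\,Uv$ is admissible for $v$, and strictly admissible unless $\nu=v$.
\end{lem}

\begin{proof}
Put $r=2\kappa(c)$ and $q=rc$. Then
\[
p-rv=(1-q)\,\nu+\tfrac r2\,(U-2)(v-c\nu).
\]
The two terms are orthogonal, and $U-2$ has norm at most $1$ on $\nu^\perp$. Therefore
\[
|p^\perp|^2+(A-r)^2\le(1-q)^2+\tfrac14r^2(1-c^2)=Q(r,q),
\]
where $Q(r,q)=1-2q+\frac34q^2+\frac14r^2$. For any real $\sigma$ we have $(A-r+\sigma)^2\ge0$, and hence
\begin{equation}\label{linear}
|p^\perp|^2\le2\sigma A+\sigma^2+Q(r,q)-2\sigma r .
\end{equation}

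Suppose first that $c\ge\frac12$. Then $q=2$ and $2\le r\le4$. With $\sigma=1$, inequality \eqref{linear} becomes
\[
|p^\perp|^2\le2(A-1)+\tfrac14(r-2)(r-6).
\]
The last term is negative unless $c=1$, when it is zero. Thus $A\ge1$, and then $2(A-1)\le4A(A-1)/(A+1)$. This proves the lemma in this case.

Now suppose that $-\frac16\le c\le\frac12$. By \eqref{kappa}, the point $(r,q)$ lies in
\[
\big([4,10]\times[0,2]\big)\ \cup\ \big(\{10\}\times[-1,0]\big)\ \cup\ \big([6,10]\times\{-1\}\big).
\]
This set is contained in the convex hull of the following five points.
\[
\begin{array}{c|ccccc}
(r,q)&(4,0)&(4,2)&(10,2)&(10,-1)&(6,-1)\\\hline
Q&5&4&25&28.75&12.75\\
Q-\frac{31}{8}r&-10.5&-11.5&-13.75&-10&-10.5
\end{array}
\]
Since $Q$ is convex, $Q-\frac{31}8r\le-10$. With $\sigma=\frac{31}{16}$, inequality \eqref{linear} gives
\[
|p^\perp|^2\le\frac{31}{8}A+\frac{961}{256}-10<\frac{31A-49}{8}.
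\]
In particular $A>1$. Strict admissibility follows from the identity
\[
4A\,\frac{A-1}{A+1}-\frac{31A-49}{8}=\frac{(A-7)^2}{8(A+1)}.\qedhere
\]
\end{proof}

\begin{lem}\label{pair}
If $p$ and $p'$ are admissible for $v$, then
\[
\ip{p+p'}{v}\ge\sqrt{4+|p-p'|^2}.
\]
The inequality is strict if $p$ is strictly admissible.
\end{lem}

\begin{proof}
Put $A=\ip pv$ and $A'=\ip{p'}v$. After squaring, the claim is that $|p^\perp-p'^\perp|^2\le4(AA'-1)$. By admissibility and the Cauchy--Schwarz inequality,
\[
\big(|p^\perp|+|p'^\perp|\big)^2\le4(A+A')\Big(\frac{A-1}{A+1}+\frac{A'-1}{A'+1}\Big)
=4(AA'-1)\,\frac{2(A+A')}{(A+1)(A'+1)},
\]
with strict inequality if $p$ is strictly admissible. The last fraction is at most $1$, because $(A+1)(A'+1)-2(A+A')=(A-1)(A'-1)\ge0$.
\end{proof}

\section{The divergence inequality}\label{divergence}

For a submanifold $L$, write $\dv_LV=\sum_i\ip{\nabla_{\zeta_i}V}{\zeta_i}$, where the $\zeta_i$ form an orthonormal basis of $T_zL$.

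\begin{prop}\label{positive}
Let $L\subset X\times Y$ be a $C^1$ submanifold of dimension $n$. At almost every $z\in L\cap\Omega$ we have $\dv_LV(z)\ge0$, with equality only if $\rho(z)=0$.
\end{prop}

\begin{proof}
Fix $z=(x,y)\in L\cap\Omega$ at which Lemma \ref{derivative} holds for both $V_X$ and $V_Y$. Choose an orthonormal basis $\zeta_1,\dots,\zeta_n$ of $T_zL$ that diagonalizes the quadratic form $\zeta\mapsto|\zeta_X|^2$. The $X$ components of the $\zeta_i$ are mutually orthogonal, and so are the $Y$ components. As $X$, $Y$ and $L$ all have dimension $n$, there are orthonormal bases $(e_i)$ of $T_xX$ and $(f_i)$ of $T_yY$ such that
\[
\zeta_i=(\cos t_i\;e_i,\ \sin t_i\;f_i).
\]
Use these bases to identify both tangent spaces with $\mathbb R^n$. Let $C$ and $E$ be the diagonal matrices with entries $\cos2t_i$ and $\sin2t_i$. For a unit vector $v$ we have $|Cv|^2+|Ev|^2=1$. The orthogonal projection $\Pi$ onto $T_zL$ is given by
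\[
\Pi(v,0)=\tfrac12\,(v+Cv,\ Ev),\qquad\Pi(0,v)=\tfrac12\,(Ev,\ v-Cv).
\]
Lemma \ref{derivative} gives
\[
\dv_LV(z)=\int_{S^{n-1}}G(v)\,dv,\qquad G(v)=D_{\Pi(v,0)}u(v)+D_{\Pi(0,v)}u'(v).
\]

Let $v$ be a vector at which \eqref{du} holds for both $u$ and $u'$. Let $\theta$ and $\eta$ be any contact points for $u(z,v)$ and $u'(z,v)$, and let $p$ and $p'$ be the corresponding vectors. Then
\begin{align*}
2G(v)&=\ip{p}{v+Cv}+\ip{p'}{v-Cv}-\ip{\nu'_\theta+\nu_\eta}{Ev}\\
&\ge\ip{p+p'}{v}-|p-p'|\,|Cv|-2\,|Ev|\\
&\ge\ip{p+p'}{v}-\sqrt{|p-p'|^2+4}.
\end{align*}
By Lemma \ref{contact}, we may apply Lemma \ref{admissible} with $U=U_\theta/a$ and with $U=U'_\eta/a'$. So $p$ and $p'$ are admissible for $v$. Lemma \ref{pair} now shows that $G(v)\ge0$, and that $G(v)>0$ unless $\nu_\theta=v$. In particular $\dv_LV(z)\ge0$.

Suppose that $\dv_LV(z)=0$. Regard $\varphi_z$ as a function on $S_xX$ through $\theta\mapsto\nu_\theta(x)$. For almost every $v$ the contact point satisfies $\nu_\theta=v$, so $u(z,v)=\varphi_z(v)$. By continuity this holds for all $v$. The definition of $u$ then gives
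\[
\varphi_z(v_1)-\varphi_z(v)\le-\tfrac1a\,k(\ip{v}{v_1})\le\tfrac52\,|v-v_1|^2
\]
for all $v,v_1\in S_xX$. Hence $\varphi_z$ has zero derivative everywhere. The sphere is connected, so $\varphi_z$ is constant, and Lemma \ref{rho}(2) shows that the constant is $0$.
\end{proof}

\section{Keeping the variation inside $\Omega$}\label{confinement}

Put $\varepsilon=\frac1{100}$. Then
\begin{equation}\label{eps}
\tfrac34-3\varepsilon-\log\tfrac{2}{1-\varepsilon}\ge\varepsilon .
\end{equation}

\begin{lem}\label{outward}
If $\varphi_z(\eta)\ge R-\varepsilon$, then $\ip{V_X(z)}{\nu_\eta(x)}\ge\frac{\varepsilon}{3n}$.
\end{lem}

\begin{proof}
Put $e=\nu_\eta(x)$. Let $v\in S_xX$ have $s=\ip ve>0$, and let $\bar v=v-2se$ be its reflection in $e^\perp$. We claim that
\begin{equation}\label{reflect}
a\,\big(u(z,v)-u(z,\bar v)\big)\ge\varepsilon s .
\end{equation}
Let $\theta$ be a contact point for $u(z,\bar v)$.

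If $\ip{\nu_\theta}{e}\ge\varepsilon$, use $\theta$ as a competitor for $u(z,v)$. Since $\kappa\ge\frac12$, the left side of \eqref{reflect} is at least
\[
k(\ip{v}{\nu_\theta})-k(\ip{\bar v}{\nu_\theta})\ge s\,\ip{\nu_\theta}{e}\ge\varepsilon s .
\]

If $\ip{\nu_\theta}{e}<\varepsilon$, then $\sin^2\frac12\angle_x(\theta,\eta)>\frac{1-\varepsilon}2$. By \eqref{mvt} and \eqref{angle},
\[
u(z,\bar v)\le\varphi_z(\theta)\le-\varphi_z(\eta)+\tfrac1a\log\tfrac2{1-\varepsilon}.
\]
Using $\eta$ as a competitor gives $u(z,v)\ge\varphi_z(\eta)+k(0)/a$. So the left side of \eqref{reflect} is at least
\[
2a(R-\varepsilon)+k(0)-\log\tfrac2{1-\varepsilon},
\]
which is at least $\varepsilon$ by \eqref{k values} and \eqref{eps}. This proves \eqref{reflect}.

Pairing each $v$ with $\bar v$, we obtain
\[
\ip{V_X}{e}=\int_{s>0}\big(u(z,v)-u(z,\bar v)\big)\,s\,dv\ge\frac\varepsilon a\int_{s>0}s^2\,dv=\frac{\varepsilon}{2an}\ge\frac{\varepsilon}{3n}.\qedhere
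\]
\end{proof}

Define $\Psi_t(z)=\exp_z(-tV(z))$.

\begin{prop}\label{invariant}
There is a $t_0>0$ such that $\Psi_t(\Omega)\subset\Omega$ for $0\le t\le t_0$.
\end{prop}

\begin{proof}
Choose $t_0$ so that $2Rt_0\le\varepsilon$ and $2R^2t_0\le\frac\varepsilon{3n}$. Let $z=(x,y)\in\Omega$ and write $\Psi_t(z)=(x_t,y_t)$. By Lemma \ref{contact}, each coordinate moves a distance at most $Rt$.

If $\varphi_z(\eta)\ge R-\varepsilon$, then Lemma \ref{outward} and the bound $U_\eta\le4$ give
\[
B_\eta(x_t)\le B_\eta(x)-\tfrac{\varepsilon}{3n}\,t+2R^2t^2\le B_\eta(x).
\]
So $\varphi_{(x_t,y)}(\eta)\le R$. For every other $\eta$ we have $\varphi_{(x_t,y)}(\eta)\le R-\varepsilon+Rt\le R$. Thus $\rho(x_t,y)\le R$. By Lemma \ref{rho}(2), it follows that $-\varphi_{(x_t,y)}\le R$ as well.

If $-\varphi_z(\eta)\ge R-\varepsilon$, the same argument in $Y$ gives $B'_\eta(y_t)\le B'_\eta(y)$. Hence
\[
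-\varphi_{(x_t,y_t)}(\eta)\le-\varphi_{(x_t,y)}(\eta)\le R .
\]
For every other $\eta$ we have $-\varphi_{(x_t,y_t)}(\eta)\le R-\varepsilon+2Rt\le R$. Therefore $\rho(x_t,y_t)\le R$.
\end{proof}

\section{The minimal cycle}\label{minimal}

We now combine Propositions \ref{positive} and \ref{invariant}.

\begin{thm}\label{moebius thm}
Let $X$ and $Y$ be complete simply connected manifolds of dimension $n\ge2$ satisfying \eqref{pinch}. Let $\Gamma$ act isometrically on both. Assume that the action on $X$ is free and properly discontinuous, and that $M=X/\Gamma$ has finite volume. Then every equivariant M\"obius homeomorphism $\partial X\to\partial Y$ extends to an equivariant isometry $X\to Y$.
\end{thm}

\begin{proof}
We first show that for every $x\in X$ there is a $y\in Y$ with $\rho(x,y)=0$. For this purpose we may pass to a subgroup of index at most $2$ and assume that $M$ is oriented.

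The function $\rho$, the field $V$ and the maps $\Psi_t$ descend to the manifold $W=(X\times Y)/\Gamma$. By \eqref{qi}, the projection $\pi:W\to M$ is proper on the closed set $\Omega/\Gamma$. Let $\mathcal C$ be the set of cycles $\Sigma$ in $W$ that are supported in $\Omega/\Gamma$ and satisfy $\pi_\#\Sigma=[M]$.

The graph of the map $\psi$ of Lemma \ref{initial} descends to a member of $\mathcal C$. Its mass is finite because $\psi$ is Lipschitz and $M$ has finite volume. Both conditions defining $\mathcal C$ pass to weak limits, the second because $\pi$ is proper on $\Omega/\Gamma$. By Section \ref{currents}, $\mathcal C$ therefore contains a cycle $\Sigma$ of least mass.

Lemma \ref{derivative} applies to the $C^1$ submanifolds carrying $\Sigma$. So $V$ has a tangential derivative $\|\Sigma\|$-almost everywhere, and both $V$ and this derivative are uniformly bounded on $\Sigma$. For a tangent vector $\zeta$, the vector $d\Psi_t(\zeta)$ is the value at time $1$ of the Jacobi field along $s\mapsto\exp_z(-stV)$ with initial value $\zeta$ and initial derivative $-t\nabla_\zeta V$. Since the curvature of $W$ is bounded, this gives
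\[
J_\Sigma\Psi_t\le1-t\,\dv_\Sigma V+C_0t^2\qquad(0\le t\le t_0)
\]
with a uniform constant $C_0$.

By Proposition \ref{invariant}, the cycle $(\Psi_t)_\#\Sigma$ is supported in $\Omega/\Gamma$. The maps $\pi\circ\Psi_s$, $0\le s\le t$, stay within bounded distance of $\pi$ on $\Omega/\Gamma$, so they form a proper homotopy there. Hence $(\Psi_t)_\#\Sigma\in\mathcal C$, and
\[
\mathbf M(\Sigma)\le\mathbf M\big((\Psi_t)_\#\Sigma\big)\le(1+C_0t^2)\,\mathbf M(\Sigma)-t\int\dv_\Sigma V\,d\|\Sigma\| .
\]
Letting $t\to0$ gives $\int\dv_\Sigma V\,d\|\Sigma\|\le0$. By Proposition \ref{positive}, $\rho=0$ almost everywhere on $\Sigma$, and hence on all of its support. This support projects onto $M$, because $\pi$ is proper on it and $\pi_\#\Sigma=[M]$. This proves the claim.

By \eqref{qi}, the point $y=F(x)$ with $\rho(x,y)=0$ is unique, and $F:X\to Y$ preserves distances. Its image is closed by completeness and open by invariance of domain, so $F$ is an isometry onto $Y$. It is equivariant for the original group, because $\rho$ is invariant under that group. Finally, Lemma \ref{rho}(1) shows that $B'_\theta\circ F-B_\theta$ is constant for each $\theta$. So $F$ extends the given boundary map.
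\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use $\Phi$ to write $M=X/\Gamma$ and $N=Y/\Gamma$. By Lemma \ref{boundary}, the dimensions agree and there is an equivariant M\"obius homeomorphism $\partial X\to\partial Y$. In case (a), apply Theorem \ref{moebius thm} with $a=a'=1$.

In case (b), rescale both metrics by the same factor, and exchange them if necessary, so that
\[
-4\le K_X\le-1,\qquad-4s^2\le K_Y\le-s^2,\qquad s\ge1 .
\]
Fix $x\in X$ and $y\in Y$. By \eqref{mvt}, the Gromov products at $x$ and at $y$ differ by a bounded amount. Hence \eqref{angle} gives
\[
\sin\tfrac12\angle_y(\theta,\eta)\le C_1\big(\sin\tfrac12\angle_x(\theta,\eta)\big)^{s/2}.
\]
A homeomorphism between connected spheres cannot be H\"older with exponent greater than $1$, so $s\le2$. Now \eqref{pinch} holds with $a=1$ and $a'=\max(1,2s/3)$, and Theorem \ref{moebius thm} applies again.
\end{proof}

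\begin{proof}[Proof of Corollary \ref{cor}]
In dimension at least $3$, a manifold and its unit tangent bundle have the same fundamental group. The number $\ell(\gamma)$ is the period of the closed orbit in the class of $\gamma$ if there is one, and is $0$ otherwise. So a conjugacy induces an isomorphism preserving $\ell$, and (1) follows from Theorem \ref{main}.

By \cite{Kn}, equality in (2) holds exactly when $h(g)\,\ell_g=h(g_0)\,\ell_{g_0}$. Rescale $g$ to have the same entropy as $g_0$ and apply Theorem \ref{main}(b).
\end{proof}

\end{document}
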